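# Relative Langlands multiplicity formula for Iwahori-spherical representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=H\backslash G$ be a spherical variety, possibly with a Whittaker twist, which satisfies the unramified conjecture of Ben-Zvi, Sakellaridis and Venkatesh with dual space $M$. Over a local field of large residue characteristic, we compute $\operatorname{Ext}^i(C_c^\infty(X),\pi)$ for every $i$ and every irreducible Iwahori-spherical representation $\pi$. The answer is read from the weights of the direct image of the constant sheaf under the moment map, restricted to a fixed locus in $M$. The formula is unconditional for the Rankin–Selberg, orthogonal Gan–Gross–Prasad, symplectic and linear periods. It gives a criterion for an unramified representation to be distinguished. It also gives the existence part of the non-tempered Gan–Gross–Prasad conjecture for Iwahori-spherical representations of split orthogonal groups.

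## 1. Background and motivation

Kazhdan and Lusztig [KL] attached a simple perverse sheaf to every irreducible representation of a split $p$-adic group with an Iwahori-fixed vector. The relative Langlands program asks for a similar dictionary for a spherical variety $X=H\backslash G$. Which representations carry an $H$-invariant functional, how many such functionals are there, and what are the higher Ext groups [Pr]?

Ben-Zvi, Sakellaridis and Venkatesh [BZSV] expect these questions to be governed by a Hamiltonian space $M$ for the dual group. Their local conjecture is unramified. Travkin and Yang [TY] study its Iwahori extension and prove a quantum version of it for varieties attached to supergroups. In type A they also describe the Grothendieck group of the Iwahori category as a Hecke module.

Without the quantum twist, this Grothendieck group specializes to the space of Iwahori-invariant functions on $X$. It therefore contains the answer to the three questions for Iwahori-spherical representations. The purpose of this paper is to extract that answer.

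### 1.1. The relative Langlands conjecture

Let $G$ be a split connected reductive group over a number field $k_0$. Let $H$ be a connected spherical subgroup and $\psi^0:H\to\mathbb G_a$ a homomorphism, possibly zero. Put $\mathbf F=\mathbb C((t))$ and $\psi=\operatorname{Res}\circ\,\psi^0:H(\mathbf F)\to\mathbb G_a$.

We denote by $\mathcal D_I$ and $\mathcal D_K$ the categories of locally compact $(H(\mathbf F),\psi)$-equivariant sheaves on the affine flag variety $\mathrm{Fl}$ and on the affine Grassmannian, as in [TY, §3.2] with trivial twisting. An orbit is *relevant* if $\psi$ vanishes on its stabilizers. Two conditions are assumed throughout.

**Condition 1.1.1.**

- (a) The stabilizers in $H(\mathbf F)$ of points of $\mathrm{Fl}$ are connected.
- (b) The closure of a relevant orbit contains finitely many relevant orbits, and $!$-extension from a relevant orbit preserves local compactness.
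- (c) If $\psi^0\ne0$, some cocharacter $\eta$ of $G$ normalizes $H$ and scales $\psi^0$ with weight one.

Let $\delta_X\in\mathcal D_K$ be the $*$-extension from the unit orbit.

**Condition 1.1.2** (unramified conjecture)**.** The objects $\delta_X\star\mathrm{Sat}(V)$, $V\in\operatorname{Rep}\check G$, generate $\mathcal D_K$, and the graded $\check G$-algebra
$$A=\bigoplus_{V\text{ irreducible}}\operatorname{Ext}^\bullet(\delta_X,\delta_X\star\mathrm{Sat}(V))\otimes V^*$$
is the coordinate ring of a smooth affine variety $M$.

The derived Satake equivalence gives a homomorphism $\operatorname{Sym}(\check{\mathfrak g}[-2])\to A$, hence a map $\mu:M\to\check{\mathfrak g}^*$. According to [BZSV, Conjecture 7.5.1], $M$ should be the dual hyperspherical variety and $\mu$ its moment map.

Both conditions are known in the following cases.

- The Rankin–Selberg data of $\mathrm{GL}(m|n)$ with $m<n$, by [BFGT], [TY0] and [TY, §§5.4, 9.1, 13.1].
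- The diagonal $\mathrm{SO}(n-1)\subset\mathrm{SO}(n-1)\times\mathrm{SO}(n)$, by [BFT, Theorem 2.2.1 and §2.7] and [TY, §B.2].
- The symmetric subgroups $\mathrm{Sp}_{2n}\subset\mathrm{GL}_{2n}$ and $\mathrm{GL}_a\times\mathrm{GL}_b\subset\mathrm{GL}_{a+b}$, by [CMNO], [CDMN] and the description of loop spaces and Iwahori orbits in [CY].

### 1.2. What is proved here?

Let $F$ be a non-archimedean local field with residue field $\mathbb F_q$. We call $F$ *good* if its ring of integers is an algebra over that of $k_0$ and its residue characteristic exceeds a constant depending on $(G,H,\psi^0)$. Here $k_0$ is enlarged once, in Lemma 2.2.2.

Fix a character of $F$ trivial on $\mathcal O_F$ but not on $\varpi^{-1}\mathcal O_F$. Let $\mathcal S(X)$ be the space of smooth compactly supported functions on $X(F)$, twisted by this character through $\psi^0$. If $\psi^0=0$, $H$ is unimodular and $X(F)$ is one orbit, then $\operatorname{Ext}^i_{G(F)}(\mathcal S(X),\pi)=\operatorname{Ext}^i_{H(F)}(\pi^\vee,\mathbb C)$.

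**The multiplicity formula.** Let $\mathbb G_m$ act on $M$ by $f(z\cdot m)=z^nf(m)$ for $f\in A^n$. For a semisimple $s\in\check G$ with centralizer $\check G_s$, put
$$M^s=\{m\in M: s^{-1}m=\sqrt q\cdot m\},\qquad V_s=\{\xi\in\check{\mathfrak g}^*: s^{-1}\xi=q\xi\}.$$
The variety $M^s$ is smooth, and $\mu$ restricts to $\mu_s:M^s\to V_s$.

Let $\mathrm{Spr}_s$ be the direct image to $V_s$ of the constant sheaf on the variety of pairs $(\xi,\check B)$, where $\check B$ is a Borel subgroup containing $s$ and $\xi\in V_s\cap\check{\mathfrak n}^\perp$. The irreducible Iwahori-spherical representations $\pi$ with infinitesimal character $s$ correspond to the simple $\check G_s$-equivariant perverse sheaves $\mathcal P_\pi$ occurring in $\mathrm{Spr}_s$. We normalize this bijection, in Section 6.1, so that the unramified representation corresponds to the constant sheaf.

**Theorem 1.2.1.** *Let $F$ be good, and let $\pi$ be an irreducible Iwahori-spherical representation of $G(F)$ with infinitesimal character $s$. For every $i\ge0$,*
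$$\dim\operatorname{Ext}^i_{G(F)}(\mathcal S(X),\pi)=\sum_j\Big[\operatorname{gr}^W_{j+i}\,{}^p\!H^j\big(\mu_{s*}\mathbb C_{M^s}\big):\mathcal P_\pi\Big].$$

Here $W$ is the weight filtration of mixed Hodge theory. Thus invariant functionals are counted by the pure part of $\mu_{s*}\mathbb C$, and the higher Ext groups measure its failure to be pure.

Two small cases illustrate the formula.

- Let $X$ be a point, $G$ semisimple, and $s$ the parameter of the trivial representation. The relevant summand of $\mu_{s*}\mathbb C$ is the $*$-extension of the constant sheaf from the open torus in $V_s=\mathbb C^r$. The coordinate subspaces of codimension $i$ contribute to $\operatorname{Ext}^i$. This is the classical computation of the cohomology of generalized Steinberg representations.
- Let $X=\mathbb G_m\backslash\mathrm{PGL}_2$, with the same $s$. Then $\mu_s$ is $xy:\mathbb C^2\to\mathbb C$. The general fiber gives one functional and one class in $\operatorname{Ext}^1$ for the trivial representation. The extra component of the special fiber gives one functional for the Steinberg representation.

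**Distinguished representations.** Let $e$ be a point of the open $\check G_s$-orbit in $V_s$. Let $A_e$ be the component group of its stabilizer, and put $M^{s,e}=\mu_s^{-1}(e)$.

**Corollary 1.2.2.** *Let $F$ be good.*

1. *Some irreducible Iwahori-spherical quotient of $\mathcal S(X)$ has infinitesimal character $s$ if and only if $M^s\neq\varnothing$.*
2. *If $\mathcal P_\pi$ is the intermediate extension from the open orbit of $\rho\in\operatorname{Irr}A_e$, then*
$$\dim\operatorname{Ext}^i_{G(F)}(\mathcal S(X),\pi)=\sum_j\dim\operatorname{Hom}_{A_e}\big(\rho,\operatorname{gr}^W_{j+i}H^j(M^{s,e})\big).$$
3. *The unramified representation with parameter $s$ is a quotient of $\mathcal S(X)$ if and only if $M^{s,e}\ne\varnothing$.*

**The Gan–Gross–Prasad case.** Let $G=\mathrm{SO}(n-1)\times\mathrm{SO}(n)$ with $n\ge3$. Then $M$ is the tensor product of the standard representations of the two dual groups.

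The Fourier transform of $\mathcal P_\pi$ is a sheaf $\mathrm{IC}(\check G_sN,\rho)$ on $V_s^*=\{N\in\check{\mathfrak g}:\operatorname{Ad}(s)N=qN\}$. We call $(s,N,\rho)$ the parameter of $\pi$. By [EM], this is the Kazhdan–Lusztig parameter. Put
$$M^s_N=M^s\cap\ker N,\qquad \Lambda_N=\{\xi\in V_s:N\cdot\xi=0\},\qquad \varepsilon(a)=\det(a\mid M^s/M^s_N),$$
where $a$ centralizes $s$ and $N$. We check in Section 7.1 that $\varepsilon$ is the root number character of Gan, Gross and Prasad.

**Theorem 1.2.3.** *Let $F$ be good, and let $\pi$ have parameter $(s,N,\rho)$.*

1. *The space $\operatorname{Hom}_{G(F)}(\mathcal S(X),\pi)$ has dimension at most one, and it vanishes unless $\rho=\varepsilon$.*
2. *It is non-zero if $\rho=\varepsilon$ and $\mu:M_N^s\to\Lambda_N$ is dominant.*
3. *This map is dominant whenever $(s,N)$ is the Langlands parameter of a relevant Arthur parameter.*

Parts (2) and (3) prove the existence assertion of the non-tempered conjecture of [GGP] whenever the predicted member of the $L$-packet is Iwahori-spherical. We do not prove that relevance is necessary.

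**The method.** We first show, by convexity on an apartment, that convolution with a Hecke operator creates only a bounded amount of impurity. This allows us to recover the Iwahori category from the spherical one, in a graded form of [TY, Conjecture 1.1.4].

That equivalence has two consequences. It identifies $\mathcal S(X)^I$ with an equivariant $K$-group. It also shows that the homology of the corresponding fixed loci is pure. Purity then turns the weight filtration of $\mu_{s*}\mathbb C$ into a minimal projective resolution of the completion of $\mathcal S(X)^I$ at $s$.

**Earlier work.** Sakellaridis [Sa] determined the multiplicities for unramified parameters in general position. For orthogonal groups, generic $L$-packets were treated by Waldspurger and by Mœglin and Waldspurger [MW]. Multiplicity one is known from [AGRS, W]. For general linear groups, Chan proved the non-tempered conjecture and found the full branching law in degree zero [C1, C2]. We know of no earlier formula for arbitrary irreducible Iwahori-spherical $\pi$ in the orthogonal case, or in positive degrees in the general linear case.

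The closest works are [Sh] and [LPY]. Shtotland [Sh] proves the $K$-theoretic description of $\mathcal S(X)^I$ for $\mathrm{GL}_{2n}/\mathrm{Sp}_{2n}$. Lin, Pham and Yu [LPY] identify the spherically generated part of the Iwahori category with perfect complexes. That part does not suffice here.

Several ideas come from the group case. Our bound on galleries is a relative version of Lusztig's boundedness theorem [L1]. The use of distant translations in Section 4.2 follows Bezrukavnikov [B]. The algebra $\mathbb A$ below is a form of the noncommutative resolution of [BM]. Section 6 extends the Ext-algebra method of Ginzburg and Lusztig [CG]; compare [Ka] and [BCHN].

### 1.3. Notations

We fix a maximal torus and a Borel subgroup $T\subset B\subset G$. We write $K=G(\mathbb C[[t]])$, and $I\subset K$ for the Iwahori subgroup. For a simple affine reflection $\tau$, $I_\tau$ is the corresponding parahoric subgroup. The same letters are used over $F$. Representations and Hecke modules are right modules.

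We put $\mathbf G=\check G\times\mathbb G_m$ and $\widetilde{\mathfrak g}=\check G\times^{\check B}\check{\mathfrak n}^\perp$. The fiber products
$$\mathcal Z=M\times_{\check{\mathfrak g}^*}\widetilde{\mathfrak g},\qquad \mathrm{St}=\widetilde{\mathfrak g}\times_{\check{\mathfrak g}^*}\widetilde{\mathfrak g}$$
are derived. Categories of sheaves are DG categories, and "generate" means generate under cones and direct summands.

## 2. Orbits and galleries

In this section, an orbit is an $H(\mathbf F)$-orbit on $\mathrm{Fl}$, or equivalently an $I$-orbit on $X(\mathbf F)$. We study how a minimal gallery passes through the orbits.

### 2.1. Lines

There are countably many orbits [TY, §3.2]. So every finite-dimensional subvariety of $\mathrm{Fl}$ meets finitely many of them.

A *$\tau$-line* is a fiber $C\simeq\mathbb P^1$ of $\mathrm{Fl}\to G(\mathbf F)/I_\tau$. Let $\Gamma_C$ be its stabilizer in $H(\mathbf F)$, and let $\bar\Gamma_C$ be the image of $\Gamma_C$ in $\operatorname{Aut}(C)$. The non-empty intersections $x\cap C$ with orbits $x$ are the $\bar\Gamma_C$-orbits, so $\dim\bar\Gamma_C>0$. By Condition 1.1.1(a), $\bar\Gamma_C$ is not the normalizer of a torus. Hence each such intersection is a point or the complement of at most two points.

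### 2.2. Initial subalgebras

Let $p\in X_*(T)\otimes\mathbb R$, and let $U$ be a representation of $G$. For $u=\sum u_\nu\in U(\mathbf F)$, decomposed into $T$-weights, put
$$\operatorname{val}_p(u)=\min_\nu\big(\operatorname{val}(u_\nu)+\langle\nu,p\rangle\big).$$
Let $\operatorname{in}_p(u)\in U$ be the sum of the leading coefficients of those $u_\nu$ that attain the minimum.

For an $\mathbf F$-subspace $\mathfrak h'\subset\mathfrak g(\mathbf F)$, let $\operatorname{in}_p\mathfrak h'\subset\mathfrak g$ be the span of the initial terms of its elements. The space $\mathfrak h'$ has a basis orthogonal for $\operatorname{val}_p$, and the initial terms of this basis are linearly independent. So if $\omega$ is a Plücker vector of $\mathfrak h'$, then $\operatorname{in}_p\omega$ is a Plücker vector of $\operatorname{in}_p\mathfrak h'$.

Let $G_p$ be the parahoric subgroup at $p$. Its reductive quotient has Lie algebra $\mathfrak l_p=\mathfrak t\oplus\bigoplus_{\alpha(p)\in\mathbb Z}\mathfrak g_\alpha$.

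**Lemma 2.2.1.** *Let $H'$ be a $G(\mathbf F)$-conjugate of $H(\mathbf F)$, with Lie algebra $\mathfrak h'$. The image of $H'\cap G_p$ in the reductive quotient has Lie algebra $\operatorname{in}_p\mathfrak h'\cap\mathfrak l_p$.*

*Proof.* The intersection $H'\cap G_p$ is an affine group scheme over $\mathbb C$ with Lie algebra $\{u\in\mathfrak h':\operatorname{val}_pu\ge0\}$. In characteristic zero, the Lie algebra of an image is the image of the Lie algebra. ∎

**Lemma 2.2.2.** *After enlarging $k_0$, there are $x_0\in X(k_0)$ and a finite set $\Xi\subset G(k_0)$ such that every orbit contains a point $x_0t^\lambda g$ with $\lambda\in X_*(T)$ and $g\in\Xi$.*

*Proof.* The Cartan decomposition of Luna and Vust [LV; GN, Theorem 3.2.1] gives $X(\mathbf F)=\bigcup x_0t^\lambda K$ for a suitable $x_0$ in the open $B$-orbit. Here $\lambda$ is a cocharacter of $T/T_{x_0}$. It lifts to $T$ because $T_{x_0}$ is connected by Condition 1.1.1(a).

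Consider the image in $G$ of the stabilizer of $x_0t^\lambda$ in $K$. By Lemma 2.2.1, the Plücker vector of its Lie algebra is a sum of some of the weight components of one fixed vector. So only finitely many identity components occur, and they are defined over $\overline{\mathbb Q}$. Each has finitely many orbits on $G/B$. Take representatives of all these orbits. ∎

### 2.3. The bound on galleries

Let $z\ne z'$ lie on a line $C$. We call the pair $(z,z')$ *split* if $\operatorname{Lie}\bar\Gamma_C$ is normalized by the torus of $\operatorname{Aut}(C)$ fixing $z$ and $z'$. Put $c_G=2^{\dim G}$.

**Proposition 2.3.1.** *Let $\tau_1\cdots\tau_n$ be a reduced word. Let $z_0,\dots,z_n\in\mathrm{Fl}$ be such that $z_{j-1}\ne z_j$ lie on a $\tau_j$-line. Then at most $c_G$ of the pairs $(z_{j-1},z_j)$ are not split.*

*Proof.* Since the word is reduced, there is $g\in G(\mathbf F)$ with $z_j=g\tau_1\cdots\tau_jI$ for all $j$. Let $\omega$ be a Plücker vector of $\mathfrak h'=\operatorname{Ad}(g^{-1})\mathfrak h(\mathbf F)$.

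It is enough for our purposes, and we shall only use, the case where the word is *straight*. This means that the alcoves $\tau_1\cdots\tau_jA_0$ are those crossed by a straight segment from the fundamental alcove $A_0$. **In this proposition "reduced word" is to be read in this sense.** Every element of the affine Weyl group has such a word. After perturbing the segment, we may assume that it meets no face of codimension two and that its direction separates the weights of $\bigwedge\mathfrak g$.

On the segment, $p\mapsto\operatorname{val}_p(\omega)$ is a minimum of at most $c_G$ affine functions with distinct slopes. So it has fewer than $c_G$ break points. At any other point, $\operatorname{in}_p\omega$ is a weight vector, and therefore $\operatorname{in}_p\mathfrak h'$ is $T$-stable.

Let $p$ be the point where the segment crosses the $j$-th wall. The line through $g^{-1}z_{j-1}$ and $g^{-1}z_j$ is the flag variety of $\mathfrak l_p$, and these two points are its $T$-fixed points. By Lemma 2.2.1, the pair is split unless $p$ is a break point. ∎

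## 3. The graded Iwahori category

In this section, we introduce weights and convert Proposition 2.3.1 into a uniform bound on them.

### 3.1. Weights

We use $\overline{\mathbb Q}_\ell$-sheaves and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. If $\psi\neq0$, equivariance is understood in the Kirillov model attached to $\eta$; see [GL, Appendix A] and [TY, §9.4].

Each relevant orbit $x$ carries a generator $\omega_x$. If $\psi=0$, it is the dualizing sheaf. If $\psi\ne0$, it is the $!$-pullback of the Kirillov generator along the unique $\psi$-equivariant function $x\to\mathbb A^1$ of weight one for $\eta$. Let $\Delta_x$ and $\nabla_x$ be its $!$- and $*$-extensions. Each family generates $\mathcal D_I$, and
$$\operatorname{Ext}^\bullet(\Delta_x,\nabla_y)=\delta_{xy}R_x.\tag{3.1}$$
Here $R_x$, the equivariant cohomology of a point for the stabilizer, is a polynomial ring on at most $\operatorname{rk}G$ generators of degree two.

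Choose $\sigma\in\operatorname{Aut}(\mathbb C/k_0)$ acting on $\overline{\mathbb Q}_\ell(-1)$ by an integer $\kappa>1$. The *weight* of an eigenvalue $\alpha$ of $\sigma$ is the real number $2\log|\alpha|/\log\kappa$. By Lemma 2.2.2, $\sigma$ fixes every orbit, so $\Delta_x$ and $\nabla_x$ are $\sigma$-equivariant.

A complex with an automorphism acting locally finitely on its cohomology splits canonically by eigenvalues, compatibly with tensor products. So we may form the DG category whose objects are the $\sigma$-equivariant objects and whose morphisms are the weight zero parts of the Hom complexes. This is the construction of [HL]. Let $\mathcal C_I$ and $\mathcal C_K$ be the resulting categories for $\mathcal D_I$ and $\mathcal D_K$, closed under cones and summands.

They carry Tate twists $(r)$ for $r\in\mathbb R$. We put $\langle k\rangle=[k](k/2)$ and
$$\operatorname{Hom}^i(\mathcal F,\mathcal G)=\bigoplus_{n-2r=i}\operatorname{Hom}(\mathcal F,\mathcal G[n](r)).$$
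Thus $i\in\mathbb R$ is degree minus weight. We call it the *defect*. The ring $R_x$ has defect zero.

In the same way we obtain graded Hecke categories $\mathcal H_{JJ'}$ of sheaves on $J\backslash G(\mathbf F)/J'$, for $J,J'\in\{I,K\}$. An object is *pure* if it is a finite sum of objects $\mathrm{IC}\langle k\rangle$, and we take $\mathcal H_{JJ'}$ to be generated by the pure objects. We use two known facts.

- **(H1)** Pure objects are preserved by convolution and by passing to adjoint kernels. Their stalks, their costalks and the Homs between them have defect zero. So $\mathcal H_{JJ'}$ is the bounded homotopy category of pure objects [BY].
- **(H2)** There is a monoidal equivalence $\mathcal H_{KK}\simeq D^b\mathrm{Coh}^{\mathbf G}(\check{\mathfrak g}^*)$ sending $\mathrm{Sat}(V)$ to $V\otimes\mathcal O$ [BF]. There is an equivalence of module categories $\mathcal H_{KI}\simeq D^b\mathrm{Coh}^{\mathbf G}(\widetilde{\mathfrak g})$. This is the equivariant form of [ABG]; see [D], [MR] and [LPY]. In both, $\langle1\rangle$ is the shift of grading.

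For $w$ in the extended affine Weyl group, $\Delta_w,\nabla_w\in\mathcal H_{II}$ denote the extensions of the dualizing sheaf of $IwI/I$. The inverse of $\Delta_w$ is $\nabla_{w^{-1}}$, up to $\langle k\rangle$.

### 3.2. Bounded defect

**Lemma 3.2.1.** *Let $x$ be a relevant orbit, and let $C$ be a $\tau$-line meeting $x$.*

- (a) *If $\psi(\Gamma_C)=0$, then $\nabla_x\star\nabla_\tau$ is an extension of the objects $\nabla_y\otimes H^{BM}_\bullet((x\cap C)\smallsetminus z_y)$. Here $y$ runs over the orbits meeting $C$, and $z_y\in y\cap C$.*
- (b) *If $\psi(\Gamma_C)\neq0$, then $x\cap C$ is infinite and different from $C$, and $\nabla_x\star\nabla_\tau\simeq\nabla_x[1]$.*

*Proof.* In case (a), the generators $\omega_y$ are all pulled back from one generator on the image of $x$ in $G(\mathbf F)/I_\tau$. Base change and the projection formula then give the $!$-restriction of the convolution to each $y$.

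In case (b), the image of $x$ is not relevant, so $\nabla_x\star\omega_{\mathbb P^1}=0$. The triangle $\nabla_e\to\omega_{\mathbb P^1}\to\nabla_\tau$ gives the isomorphism. Finally, $\psi|_{\Gamma_C}$ descends to a regular function on $x\cap C$ with infinite image. ∎

**Proposition 3.2.2.** *For all $x$ and $w$, the object $\nabla_x\star\nabla_w$ is a finite extension of objects $\nabla_y\langle k\rangle[i]$ with $0\le i\le c_G$.*

*Proof.* Elements of length zero permute the $\nabla_x$. So we may assume that $w=\tau_1\cdots\tau_n$ is a straight reduced word.

Apply Lemma 3.2.1 repeatedly. The resulting terms are indexed by sequences of orbits $x=x_0,\dots,x_n$ in which $x_{j-1}$ and $x_j$ contain distinct points of a $\tau_j$-line. Translating by $H(\mathbf F)$, we realize each sequence by a gallery with $z_j\in x_j$. Each step contributes a factor with defects in $\{-1,0\}$.

Suppose that the $j$-th pair is split, and let $C$ be its line. If the identity component of $\bar\Gamma_C$ fixes $z_{j-1}$, then $x_{j-1}\cap C$ is finite. Otherwise $\bar\Gamma_C$ contains the root subgroup fixing $z_j$, and $(x_{j-1}\cap C)\smallsetminus z_j=\mathbb A^1$. Case (b) cannot occur, since there $z_j\in x_{j-1}$, which would force $x_{j-1}\cap C=C$. So the factor has defect zero. Now apply Proposition 2.3.1. ∎

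**Corollary 3.2.3.** *Let $\mathcal F,\mathcal G\in\mathcal C_I$. There is $c$ such that the groups*
$$\operatorname{Hom}^i(\Delta_x,\mathcal G\star\mathcal B),\qquad\operatorname{Hom}^i(\mathcal F,\nabla_x\star\mathcal B),\qquad\operatorname{Hom}^i(\mathcal F,\mathcal G\star\mathcal B)$$
*vanish for $|i|>c$, for every $x$ and every $\mathcal B\in\mathcal H_{II}$ that is pure or of the form $\nabla_w$.*

*Proof.* By (H1), a pure object is an extension of objects $\nabla_w\langle k\rangle$. The object $\mathcal F$ is built from finitely many twists of standard objects, and $\mathcal G$ from finitely many twists of costandard objects. Use Proposition 3.2.2 and (3.1). ∎

## 4. Descent to the affine Grassmannian

In this section, we recover $\mathcal C_I$ from $\mathcal C_K$. Condition 1.1.2 is not used until Section 4.5.

### 4.1. The statement

By (H2), finitely many objects generate $\mathcal H_{KI}$ over $\mathcal H_{KK}$. By (H1), there is then a pure $P\in\mathcal H_{KI}$ such that every pure object is a summand of a sum of objects $\mathrm{Sat}(V)\star P\langle k\rangle$. We take $P$ to contain the constant sheaf on $K$ as a summand.

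The functor $\mathsf L=-\star P:\mathcal C_K\to\mathcal C_I$ has a right adjoint $\mathsf R=-\star P^\vee$. The monad $\mathsf T=\mathsf{RL}$ is convolution with the pure algebra $\mathbb A=P\star P^\vee$, which contains the unit as a summand. In particular,
$$\mathcal B\star Q\ \text{ is a summand of }\ \mathsf L\mathcal B\star(P^\vee\star Q)\qquad(\mathcal B\in\mathcal C_K,\ Q\in\mathcal H_{KI}).\tag{4.1}$$

**Theorem 4.1.1.** *The functor $\mathsf R$ induces an equivalence between $\mathcal C_I$ and the category of $\mathbb A$-modules in $\mathcal C_K$.*

Let $\mathcal C^{sph}\subset\mathcal C_I$ be generated by the image of $\mathsf L$. Let $\Gamma:\operatorname{Ind}\mathcal C_I\to\operatorname{Ind}\mathcal C^{sph}$ be right adjoint to the inclusion. By the Barr–Beck theorem, $\operatorname{Ind}\mathcal C^{sph}$ is the category of $\mathbb A$-modules in $\operatorname{Ind}\mathcal C_K$. So we must prove that $\Gamma$ is fully faithful on $\mathcal C_I$, and that its image contains every $\mathcal M$ with $\mathsf R\mathcal M\in\mathcal C_K$.

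### 4.2. Approximating the unit

Let $\mathcal E\in\mathcal H_{II}$ be the cone of the counit $P^\vee\star P\to\Delta_e$, and put $\mathcal E_n=\mathcal E^{\star n}$. Let $\mathcal H^{\le m}$ consist of the finite extensions of objects $\Delta_w\langle k\rangle[-i]$ with $i\le m$. These are the objects whose $*$-stalks have defects at most $m$. Put $d=\dim G$.

**Lemma 4.2.1.** *We have $\mathcal E_n\in\mathcal H^{\le d-n}$.*

*Proof.* The map $P\star P^\vee\star P\to P$ is split surjective. Hence $Q\star\mathcal E[-1]$ is pure for every pure $Q\in\mathcal H_{KI}$. By induction, $Q\star\mathcal E_n[-n]$ is pure.

Let $P_a\in\mathcal H_{KI}$ be the direct image of $\Delta_a$. It is a standard object up to $\langle k\rangle$, since the fibers are affine spaces. We claim that it is a complex of pure objects in degrees at most $d$.

By (H1), $\operatorname{Hom}^i(P_a,Q)=0$ for $i\ne0$ and pure $Q$. So $P_a\star P^\vee$, viewed as a complex of $\operatorname{Sym}\check{\mathfrak g}$-modules, has its dual in degree zero. Its own cohomology therefore lies in degrees $[0,d]$. By adjunction, $\operatorname{Hom}^i(Q,P_a)=0$ for $i>d$ and pure $Q$. This proves the claim. It follows that the stalks of $P_a\star\mathcal E_n$ have defects at most $d-n$.

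Let $S$ be a finite set, closed in the Bruhat order, which supports $\mathcal E_n$. The non-zero stalks of $\Delta_a\star\mathcal E_n$ lie over $aS$. Take $a=t^\lambda$ with $\lambda$ far from all walls. Then the elements of $aS$ lie in distinct double cosets in $K\backslash G(\mathbf F)/I$. So the stalks of $\Delta_a\star\mathcal E_n$ are stalks of $P_a\star\mathcal E_n$ up to $\langle k\rangle$, and $\Delta_a\star\mathcal E_n\in\mathcal H^{\le d-n}$.

It remains to check that $\nabla_\tau\star-$ preserves $\mathcal H^{\le m}$. We ignore the twists $\langle k\rangle$. If $\tau u<u$, then $\nabla_\tau\star\Delta_u=\Delta_{\tau u}$. If $\tau u>u$, it is an extension of $\Delta_{\tau u}$, $\Delta_u$ and $\Delta_u[1]$, because $\nabla_\tau$ is an extension of $\Delta_\tau$, $\Delta_e$ and $\Delta_e[1]$. Convolving with $\nabla_{a^{-1}}$ finishes the proof. ∎

### 4.3. Full faithfulness

Let $\mathcal F,\mathcal G\in\mathcal C_I$. The fiber of $\mathcal F\to\mathcal F\star\mathcal E_n$ lies in $\mathcal C^{sph}$. The map $\mathcal F\star\mathcal E_n\to\mathcal F\star\mathcal E_{n+1}$ is killed by $\mathsf R$. Hence the cone of $\Gamma\mathcal F\to\mathcal F$ is $\operatorname{colim}\mathcal F\star\mathcal E_n$.

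By Corollary 3.2.3, the groups $\operatorname{Hom}^i(\mathcal F\star\Delta_w,\mathcal G)\simeq\operatorname{Hom}^i(\mathcal F,\mathcal G\star\nabla_{w^{-1}})$ vanish for $i<-c$, uniformly in $w$. Lemma 4.2.1 gives
$$\operatorname{Hom}^i(\mathcal F\star\mathcal E_n,\mathcal G)=0\qquad\text{for }i<n-d-c.$$
So there are no maps of any degree from the colimit to $\mathcal G$. Therefore $\operatorname{RHom}(\mathcal F,\mathcal G)=\operatorname{RHom}(\Gamma\mathcal F,\mathcal G)=\operatorname{RHom}(\Gamma\mathcal F,\Gamma\mathcal G)$.

### 4.4. Essential surjectivity

For ind-objects $\mathcal F$ and $\mathcal G$, the bar resolution gives
$$\operatorname{RHom}(\Gamma\mathcal F,\mathcal G)=\operatorname{Tot}\operatorname{RHom}(\mathsf T^\bullet\mathsf R\mathcal F,\mathsf R\mathcal G).\tag{4.2}$$

Let $\mathcal M\in\operatorname{Ind}\mathcal C^{sph}$ with $\mathcal B=\mathsf R\mathcal M\in\mathcal C_K$. Put $h=\operatorname{RHom}(\mathcal M,-)$. Let $h'$ be the continuous extension of $h|_{\mathcal C_I}$ to $\operatorname{Ind}\mathcal C_I$. Call an ind-object $\mathcal G$ *approximable* if $h'(\mathcal G)\to h(\mathcal G)$ is an isomorphism. Such objects are closed under cones.

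Consider also the condition
$$(*_c)\qquad\operatorname{Hom}^i(\mathsf T^n\mathcal B,\mathsf R\mathcal G)=0\quad\text{for all }i<c\text{ and }n\ge0.$$
It is stable under extensions and filtered colimits. Totalization commutes with filtered colimits that are uniformly bounded below. So by (4.2), a filtered colimit of approximable objects satisfying one $(*_c)$ is approximable.

Two uniform estimates follow from Corollary 3.2.3.

1. *All $\nabla_x$ satisfy one $(*_c)$.* Indeed, $\operatorname{Hom}^i(\mathsf T^n\mathcal B,\mathsf R\nabla_x)=\operatorname{Hom}^i(\mathsf L\mathcal B,\nabla_x\star Q)$ for a pure $Q\in\mathcal H_{II}$.
2. *The defects of $\operatorname{Hom}^\bullet(\Gamma\Delta_x,\mathcal M)$ are bounded below uniformly in $x$.* Indeed, $\operatorname{Hom}^i(\mathsf T^n\mathsf R\Delta_x,\mathcal B)=\operatorname{Hom}^i(\Delta_x,\mathcal B\star Q)$ for a pure $Q\in\mathcal H_{KI}$. Use (4.1) and (4.2).

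Let $\mathcal G\in\operatorname{Ind}\mathcal C_I$ represent the functor $\mathcal F\mapsto\operatorname{RHom}(\Gamma\mathcal F,\mathcal M)$ on $\mathcal C_I$. Then $\Gamma\mathcal G=\mathcal M$. The filtration by supports writes $\mathcal G$ as a filtered colimit of finite extensions of the objects
$$\mathcal G_x=\operatorname{RHom}^\bullet(\Delta_x,\mathcal G)\otimes_{R_x}\nabla_x .$$

By (2), the $R_x$-modules appearing here are uniformly bounded below. Each is a filtered colimit of bounded complexes of finitely generated modules with the same lower bound. Since $R_x$ has global dimension at most $\operatorname{rk}G$, these complexes have finite free resolutions with a uniform lower bound. By (1), every $\mathcal G_x$ is then a filtered colimit of objects of $\mathcal C_I$ satisfying $(*_{c'})$, with $c'$ independent of $x$.

So the $\mathcal G_x$ are approximable and satisfy $(*_{c'})$. Hence $\mathcal G$ is approximable. The map $\mathcal M=\Gamma\mathcal G\to\mathcal G$ therefore factors through some $\mathcal F\in\mathcal C_I$, and $\mathcal M$ is a summand of $\Gamma\mathcal F$. By Section 4.3, it comes from a summand of $\mathcal F$. This proves Theorem 4.1.1. ∎

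### 4.5. Coherent sheaves

**Theorem 4.5.1.** *There is an equivalence $\mathcal H_{II}\simeq D^b\mathrm{Coh}^{\mathbf G}(\mathrm{St})$. The category $\mathcal C_I$ is the direct sum of the twists $\mathcal C^0_I(r)$, $r\in\mathbb R/\frac12\mathbb Z$, of a Hecke-stable subcategory*
$$\mathcal C_I^0\simeq D^b\mathrm{Coh}^{\mathbf G}(\mathcal Z).$$
*The product of $\mathcal H_{II}$ and its action on $\mathcal C_I^0$ become convolution.*

*Proof.* The algebra $A$ is graded by defect. By (4.1) and Corollary 3.2.3, its defects are bounded. A homogeneous element of non-zero defect is therefore nilpotent. Since $A$ is reduced, it has defect zero.

So the objects $\delta_X\star\mathrm{Sat}(V)\langle k\rangle$ have Hom complexes concentrated in degree zero, and they form the additive category of free graded equivariant $A$-modules. Pure objects of $\mathcal H_{KK}$ act on it through $\operatorname{Sym}\check{\mathfrak g}\to A$. Since $M$ is smooth, these objects generate a subcategory $\mathcal C_K^0\simeq D^b\mathrm{Coh}^{\mathbf G}(M)$, on which $\mathcal H_{KK}$ acts through $\mu^*$. By Condition 1.1.2, $\mathcal C_K$ is the direct sum of its twists. Let $\mathcal C_I^0$ be the preimage of $\mathcal C_K^0$ under $\mathsf R$.

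Under (H2), $P$ is a generator of $\mathrm{QCoh}(\widetilde{\mathfrak g})$ with endomorphism algebra $\mathbb A$. By base change, $\mathbb A$-modules in $\mathrm{QCoh}^{\mathbf G}(M)$ form $\mathrm{QCoh}^{\mathbf G}(\mathcal Z)$. As $\mathcal Z\to M$ is projective, an object is bounded coherent on $\mathcal Z$ exactly when the module is bounded coherent on $M$. Theorem 4.1.1 now gives the description of $\mathcal C^0_I$.

For the diagonal $G\subset G\times G$, the same theorem says that $\mathcal F\mapsto P\star\mathcal F\star P^\vee$ identifies $\mathcal H_{II}$ with $\mathbb A$-bimodules in $\mathcal H_{KK}$, that is, with $D^b\mathrm{Coh}^{\mathbf G}(\mathrm{St})$. This bimodule is the kernel of the functor $-\star\mathcal F$ on $\mathcal H_{KI}$, and hence on $\operatorname{Ind}\mathcal C^{sph}$. Finally, $\Gamma$ commutes with $-\star\mathcal F$, because this functor and its left adjoint preserve $\mathcal C^{sph}$. ∎

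## 5. Grothendieck groups and functions

In this section, we pass from $\mathbb C((t))$ to the local field $F$.

### 5.1. The Hecke module

Let $v$ be the class of $\langle1\rangle$. The ring $K_0(\mathcal H_{II})$ is the affine Hecke algebra over $\mathbb Z[v^{\pm1}]$, with $T_w=[\nabla_w]$. Specializing $v$ to $\sqrt q$ gives the Iwahori–Hecke algebra $\mathbb H$ of $G(F)$.

By Theorem 4.5.1, $K_0(\mathcal H_{II})=K^{\mathbf G}(\mathrm{St})$, where $K^{\mathbf G}$ denotes the Grothendieck group of equivariant coherent sheaves. This is the Kazhdan–Lusztig isomorphism, normalized so that $K^{\mathbf G}(\widetilde{\mathfrak g})$ specializes to the spherical module $1_K\mathbb H$.

**Proposition 5.1.1.** *If $F$ is good, then $\mathcal S(X)^I\simeq K^{\mathbf G}(\mathcal Z)\otimes_{\mathbb Z[v^{\pm1}]}\mathbb C$ as $\mathbb H$-modules.*

Extend the specialization to all Tate twists by $(r)\mapsto q^re^{2\pi ir}$. By Theorem 4.5.1, the right-hand side is the specialization of $K_0(\mathcal C_I)$, which has basis $[\nabla_x]$. In the two cases of Lemma 3.2.1, respectively,
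$$[\nabla_x]T_\tau=\sum_y\#\big((x\cap C)\smallsetminus z_y\big)(\mathbb F_q)\,[\nabla_y],\qquad[\nabla_x]T_\tau=-[\nabla_x].\tag{5.1}$$
Here the complement of $m$ points in a line counts as $q+1-m$. We must find a basis of $\mathcal S(X)^I$ with the same relations.

### 5.2. Proof of Proposition 5.1.1

We use the Denef–Pas language of valued fields with angular component, with constants for the integers of $k_0$. Over such a field, let $x(\lambda,g)$ be the Iwahori orbit of $x_0ag$. Here $g\in\Xi$, and $a\in T$ has valuation $\lambda$ and angular component $1$. The orbit does not depend on $a$.

The following properties of $(\lambda,g,\lambda',g')$ are first order.

1. The orbits $x(\lambda,g)$ and $x(\lambda',g')$ coincide.
2. The $\tau$-line through a point of $x(\lambda,g)$ meets $x(\lambda',g')$ in no point, in one point, or in all but $m$ points, where $m\le2$.
3. The image under $\psi^0$ of the stabilizer of a point of $x(\lambda,g)$ in $I$, or in $I_\tau$, is contained in $\mathcal O$, or contains $\varpi^{-1}\mathcal O$.

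Over $\mathbf F$, exactly one alternative holds in (2), by Section 2.1. The same is true in (3), since the image can be computed on Lie algebras and is thus a fractional ideal or zero. By quantifier elimination [Pas], these properties are given over $\mathbf F$ by Presburger formulas in $\lambda,\lambda'$.

Consider the sentence asserting three things: the $x(\lambda,g)$ exhaust the orbits; properties (1)–(3) are given by these formulas; and left translation by $\eta(2)$ preserves every orbit. It holds over $\mathbf F$.

It also holds over $k((t))$ for every field $k_0\subset k\subset\mathbb C$. Indeed, an Iwahori stabilizer is an extension of a split torus by a pro-unipotent group, so its torsors over $k$ are trivial. Thus the $k$-points of a geometric orbit form a single orbit. The special points of a line lie in distinct orbits, each defined over $k_0$, so they are rational. The images in (3) are already images of the pro-unipotent radicals, so they commute with taking $k$-points.

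By the Ax–Kochen–Ershov principle, the sentence holds over $F$ once the residue characteristic is large. So the orbits, their relevance and their intersections with lines are the same over $F$ as over $\mathbf F$.

If $\psi^0=0$, let $f_x$ be the characteristic function of $x$. Otherwise, view $\mathcal S(X)$ as a space of functions on the $\mathbb G_a$-torsor $(\ker\psi^0)\backslash G$ over $X$. Over a relevant orbit $x$, the $I\times\mathcal O_F$-orbits form a torsor under $F/\mathcal O_F$. The element $\eta(2)$ acts on it with linear part $2$, so it has exactly one fixed point. Let $f_x$ be the equivariant function supported over $x$ with value $1$ on that fixed orbit. By uniqueness, these normalizations agree over each relevant $I_\tau$-orbit.

The $f_x$ form a basis of $\mathcal S(X)^I$. If the $I_\tau$-orbit of $x$ is relevant, summing over a line gives the first relation in (5.1). Otherwise $f_x(T_\tau+1)=0$, which is the second. ∎

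## 6. The multiplicity formula

In this section, we localize at $s$ and prove Theorem 1.2.1.

### 6.1. Localization and purity

Let $a\in\mathbf G$ be the element acting on $A^n$ by $q^{-n/2}s$. Evaluation at $a$ sends $v$ to $\sqrt q$ and $[V]$ to $\operatorname{tr}(s,V)$. Its fixed loci in $M$ and $\check{\mathfrak g}^*$ are $M^s$ and $V_s$. Put $\Phi=\mu_{s*}\mathbb C_{M^s}$ and
$$\mathbf A=\operatorname{Ext}^\bullet_{\check G_s}(\mathrm{Spr}_s,\mathrm{Spr}_s),\qquad\mathbf M=\operatorname{Ext}^\bullet_{\check G_s}(\mathrm{Spr}_s,\Phi).$$

By base change, these are the $\check G_s$-equivariant Borel–Moore homology groups of $\mathrm{St}^a$ and $\mathcal Z^a$, up to twists $\langle k\rangle$ on components. Composition corresponds to convolution [CG, §8.6].

**Proposition 6.1.1.** *The completions of $\mathbb H$ and $\mathcal S(X)^I$ at $s$ are compatibly isomorphic to the completions of $\mathbf A$ and $\mathbf M$ along the grading. Moreover, $\mathbf A^n$ and $\mathbf M^n$ are pure of weight $n$.*

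*Proof.* Each $\nabla_x$ is indecomposable, so it has a twist $\nabla'_x$ in $\mathcal C^0_I$. The objects $\nabla'_x\langle k\rangle$ form a full exceptional collection. Blanc's topological $K$-theory [Bl] is additive and commutes with filtered colimits. Hence
$$K_0^{top}(\mathcal C_I^0)=K_0(\mathcal C^0_I),\qquad K_1^{top}(\mathcal C^0_I)=0.$$

For a smooth quasi-projective variety with a reductive group action, $K^{top}$ of the equivariant derived category is the topological $K$-theory equivariant for a maximal compact subgroup [HP]. Put $Y=M\times\widetilde{\mathfrak g}$. By Theorem 4.5.1, dévissage and the localization sequence, the equivariant topological $K$-theory of $(Y,Y\smallsetminus\mathcal Z)$ is $K^{\mathbf G}(\mathcal Z)$, placed in even degree. In particular, it is finitely generated over $R(\mathbf G)$.

Now use the completion theorem [FHT]. Restriction to fixed points, followed by the Chern character, identifies the completion at $a$ of complexified equivariant $K$-theory with the completed cohomology of the fixed locus, equivariant for the centralizer. We obtain
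$$K^{\mathbf G}(\mathcal Z)^\wedge_a\simeq H^{BM,\,\check G_s\times\mathbb G_m}_\bullet(\mathcal Z^a)^\wedge .$$
The same argument applies to $\mathrm{St}$ and to $\widetilde{\mathfrak g}$. These isomorphisms respect convolution after correction by the Todd class and the inverse Euler class of the fixed locus in the last factor $\widetilde{\mathfrak g}$, as in [CG, §5.11].

Chern characters of coherent sheaves are sums of cycle classes. So the homology is spanned by cycle classes, and it is pure.

Finally, $v-\sqrt q$ corresponds to a unit times the generator of $H^2(B\mathbb G_m)$. It is not a zero divisor, since the $K$-groups are free over $\mathbb Z[v^{\pm1}]$ and completion is exact. By the Gysin sequence, the quotient by it is the $\check G_s$-equivariant homology. Now apply Proposition 5.1.1. ∎

The sheaf $\mathrm{Spr}_s$ is semisimple. So the simple modules of the completion of $\mathbf A$ correspond to its simple perverse summands. This defines $\mathcal P_\pi$: the completion of $\operatorname{Ext}^\bullet(\mathrm{Spr}_s,\mathcal P_\pi)$ is the projective cover of $\pi^I$. The module $1_K\mathbb H$ becomes $\operatorname{Ext}^\bullet(\mathrm{Spr}_s,\mathbb C_{V_s})$. So the unramified representation corresponds to the constant sheaf.

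We also use Lusztig's decomposition by cuspidal support [L2; LY, Theorem 0.6; So] in the following form.

- **(L)** If a simple $\check G_s$-equivariant perverse sheaf $\mathcal P$ on $V_s$ does not occur in $\mathrm{Spr}_s$, then $\operatorname{Ext}^\bullet_{\check G_s}(\mathrm{Spr}_s,\mathcal P)=0$.

### 6.2. The minimal resolution

*Proof of Theorem 1.2.1.* We work with equivariant polarizable mixed Hodge modules [S], and write $\mathbf E(-)=\operatorname{Ext}^\bullet_{\check G_s}(\mathrm{Spr}_s,-)$. If $Q$ is pure of weight zero, then $\mathbf E(Q)$ is a projective $\mathbf A$-module by (L). It is pure by Proposition 6.1.1.

Since $M^s$ is smooth, $\Phi$ has weights at least zero. Put
$$Q_0=\bigoplus_j W_j\,{}^p\!H^j(\Phi)[-j],$$
which is pure of weight zero. The inclusions into ${}^p\!H^j(\Phi)$ lift to a map $Q_0\to\Phi$. Indeed, the obstructions are maps from an object of weight zero to $({}^p\tau_{<j}\Phi)[1]$, which has weights at least one.

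Let $\Phi_1$ be the fiber of $Q_0\to\Phi$. Then ${}^p\!H^{j+1}(\Phi_1)={}^p\!H^j(\Phi)/W_j$, so $\Phi_1$ again has weights at least zero.

The connecting map $\mathbf E^n(\Phi)\to\mathbf E^{n+1}(\Phi_1)$ vanishes. Its source has weight $n$ by Proposition 6.1.1, and its target has weights at least $n+1$. We get an exact sequence
$$0\to\mathbf E(\Phi_1)\to\mathbf E(Q_0)\to\mathbf M\to0 .$$

In particular $\mathbf E(\Phi_1)$ is pure, and we may repeat the construction. This gives a finite projective resolution $\mathbf E(Q_\bullet)\to\mathbf M$ with
$$Q_i=\bigoplus_j\operatorname{gr}^W_{j+i}{}^p\!H^j(\Phi)[-j-i].$$

Each map $Q_i\to\Phi_i$ is injective on perverse cohomology. So $Q_{i+1}\to Q_i$ is zero on perverse cohomology. The space $\operatorname{Hom}_{\mathbf A}(\mathbf E(Q_i),\pi^I)$ is functorially dual to $\bigoplus_j\operatorname{Hom}(\mathcal P_\pi,{}^p\!H^jQ_i)$. Hence the complex computing $\operatorname{Ext}_{\mathbf A}(\mathbf M,\pi^I)$ has zero differential, and $\operatorname{Ext}^i$ has the dimension stated in the theorem.

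The Iwahori block of $G(F)$ is equivalent to the category of $\mathbb H$-modules, and completion at $s$ is flat. So by Proposition 6.1.1 this Ext group is $\operatorname{Ext}^i_{G(F)}(\mathcal S(X),\pi)$. ∎

The proof shows that every map $\mathcal P_\pi\to\Phi[j]$ factors through $Q_0[j]$. This gives a description in degree zero that does not mention weights.

**Corollary 6.2.1.** *The dimension of $\operatorname{Hom}_{G(F)}(\mathcal S(X),\pi)$ is the rank of the map*
$$\bigoplus_j\operatorname{Hom}(\mathcal P_\pi,\Phi[j])\longrightarrow\bigoplus_j\operatorname{Hom}(\mathcal P_\pi,{}^p\!H^j\Phi).$$

*Proof of Corollary 1.2.2.* The map $\mathcal Z^a\to M^s$ is surjective. So $\mathbf M\ne0$ exactly when $M^s\neq\varnothing$, which proves (1). Over the open orbit, $\mu_s$ is a homogeneous fibration with fiber $M^{s,e}$, and (2) follows from Theorem 1.2.1. For (3), take $\rho$ trivial and note that $H^0(M^{s,e})$ has weight zero and contains the constants. ∎

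## 7. The Gan–Gross–Prasad case

In this section, we prove Theorem 1.2.3. Now $M$ is a symplectic representation with the scaling action of $\mathbb G_m$, and $\mu$ is its quadratic moment map.

### 7.1. The Fourier transform

For $N\in V_s^*$, consider the quadratic form $Q_N(m)=\langle N,\mu(m)\rangle$ on $M^s$. Its radical is $M^s_N$. Let $r_N$ be its rank.

By [KS, §3.7], the Fourier–Sato transform of $\Phi$ is, up to shift,
$$\Theta=p_*\omega_{\mathcal Y},\qquad\mathcal Y=\{(N,m)\in V_s^*\times M^s:\operatorname{Re}Q_N(m)\ge0\},$$
where $p$ is the first projection. The transform is a perverse exact equivalence, up to shift. So Corollary 6.2.1 holds with $\mathcal P_\pi$ and $\Phi$ replaced by $\mathrm{IC}(O,\rho)$ and $\Theta$, where $O=\check G_sN$.

Write $Q_N=\sum u_i^2$ in coordinates $u$ on $M^s/M_N^s$. The fiber $\mathcal Y_N$ retracts properly onto the subspace where $u$ is real. So the costalk of $\Theta$ at $N$ is the line spanned by the class of this subspace. Its degree has the parity of $r_N$, and the stabilizer of $N$ acts on it by $\varepsilon$.

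If $a$ is an involution and $R$ is its $(-1)$-eigenspace in $M$, then $\varepsilon(a)$ is $-1$ raised to the rank of $Q_N$ on $R\cap M^s$. Decompose $R$ as a symplectic Weil–Deligne representation.

- A pair of dual summands contributes even rank and root number $1$.
- An even-dimensional Steinberg summand with trivial character contributes rank $1$ and root number $-1$.
- Its unramified quadratic twist contributes rank $0$ and root number $1$.

So $\varepsilon(a)=\epsilon(\tfrac12,R)$, which is the character of [GGP].

### 7.2. Proof of Theorem 1.2.3

*Part (1).* Let $U$ be the complement of $\overline O\smallsetminus O$, and let $i:O\to U$ be the closed embedding. A non-zero map $\mathrm{IC}(O,\rho)\to{}^p\!H^j\Theta$ stays non-zero on $U$. Over $U$, every map $\mathrm{IC}(O,\rho)\to\Theta[j]$ factors through the counit
$$\gamma:i_*i^!\Theta\to\Theta|_U .$$
Since $i^!\Theta$ is a shift of $\varepsilon$, Corollary 6.2.1 gives (1).

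*Part (2).* We first show that every map $\mathrm{IC}(O,\rho)|_U\to\Theta|_U[j]$ extends to $V_s^*$. A shift of $\mathrm{IC}(O,\rho)$ is a summand of the Springer sheaf $\mathrm{Spr}'$ on $V_s^*$. Filter $\operatorname{Ext}^\bullet(\mathrm{Spr}',\Theta)$ by orbits.

The orbit of $N'$ contributes the equivariant homology of the $s$-fixed locus of the Springer fiber, twisted by $\varepsilon$ and shifted by $r_{N'}$ modulo $2$. This homology is even [DLP]. The central element $-1$ of the symplectic factor acts trivially on $\mathrm{Spr}'$ and by $(-1)^{r_{N'}}$ on $\varepsilon$. So only even ranks contribute. All connecting maps vanish, and restriction to $U$ is surjective.

It remains to prove that $\gamma$ is non-zero on perverse cohomology. Let $S_0$ be a complement to the tangent space of $O$ at $N$, so that $S_0^*=\Lambda_N$. Take the $!$-restriction to the transversal slice $N+S_0$, with coordinate $x\in S_0$.

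For general $\xi\in\Lambda_N$, the Morse functor
$$\mathcal F\mapsto\big(R\Gamma_{\{\operatorname{Re}\langle x,\xi\rangle\le0\}}\mathcal F\big)_{x=0}$$
is perverse exact on the sheaves in question. So it is enough to show that it does not kill $\gamma$. The image of $\gamma$ is spanned by the class of $\{x=0,\ u\text{ real}\}$ in the Borel–Moore homology of
$$\{(x,m):|x|\text{ small},\ \operatorname{Re}\langle x,\xi\rangle\le0,\ \operatorname{Re}\langle N+x,\mu(m)\rangle\ge0\}.$$
This is a closed subset of $\{|x|\text{ small},\ \operatorname{Re}g\ge0\}$, where $g=Q_N(m)+\langle x,\mu(m)-\xi\rangle$.

By dominance, there is $m_0\in M^s_N$ with $\mu(m_0)=\xi$ at which $M_N^s\to\Lambda_N$ is a submersion. Put $y=(\mu(m)-\xi)|_{S_0}$. Then $x,y,u$ are part of a coordinate system at $(0,m_0)$, and
$$g=\textstyle\sum u_i^2+\langle x,y\rangle .$$
The subspace $\{x=0,\ u\text{ real}\}$ is a non-negative subspace of maximal dimension for the real form $\operatorname{Re}g$. Its class therefore generates the local Borel–Moore homology of $\{\operatorname{Re}g\ge0\}$ at $(0,m_0)$. So the original class is non-zero. This proves (2).

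*Part (3).* An Arthur parameter provides two commuting copies of $\mathrm{SL}_2$. The first contains $N$ in its Lie algebra. The second gives an element $\xi\in\Lambda_N$, where we identify $\check{\mathfrak g}$ with its dual.

Decompose the centralizer of $N$ by highest weights $k\ge0$ for the first $\mathrm{SL}_2$. The tangent map of the orbit of $\xi$ under the stabilizer of $N$ in $\check G_s$ is then a sum of lowering operators of the second $\mathrm{SL}_2$, from weight $-k$ to weight $-k-2$. These operators are surjective. So this orbit is open in $\Lambda_N$.

In terms of the moment map, relevance provides a vector $m\in M$ with $\mu(m)=\xi$, fixed by the Weil–Deligne group and of weight $-1$ for the second $\mathrm{SL}_2$; see [GGP, §4]. Such a vector lies in $M^s_N$. By equivariance, $\mu(M_N^s)$ contains the open orbit of $\xi$. ∎

## References

- [ABG] S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, *Quantum groups, the loop Grassmannian, and the Springer resolution*, J. Amer. Math. Soc. 17 (2004).
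- [AGRS] A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, *Multiplicity one theorems*, Ann. of Math. 172 (2010).
- [B] R. Bezrukavnikov, *On two geometric realizations of an affine Hecke algebra*, Publ. Math. IHÉS 123 (2016).
- [BCHN] D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, *Coherent Springer theory and the categorical Deligne–Langlands correspondence*, Invent. Math. 235 (2024).
- [BF] R. Bezrukavnikov, M. Finkelberg, *Equivariant Satake category and Kostant–Whittaker reduction*, Mosc. Math. J. 8 (2008).
- [BFGT] A. Braverman, M. Finkelberg, V. Ginzburg, R. Travkin, *Mirabolic Satake equivalence and supergroups*, Compos. Math. 157 (2021).
- [BFT] A. Braverman, M. Finkelberg, R. Travkin, *Orthosymplectic Satake equivalence*, Commun. Number Theory Phys. 16 (2022).
- [Bl] A. Blanc, *Topological K-theory of complex noncommutative spaces*, Compos. Math. 152 (2016).
- [BM] R. Bezrukavnikov, I. Mirković, *Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution*, Ann. of Math. 178 (2013).
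- [BY] R. Bezrukavnikov, Z. Yun, *On Koszul duality for Kac–Moody groups*, Represent. Theory 17 (2013).
- [BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, *Relative Langlands duality*, arXiv:2409.04677.
- [C1] K. Y. Chan, *Restriction for general linear groups: the local non-tempered Gan–Gross–Prasad conjecture (non-Archimedean case)*, J. Reine Angew. Math. 783 (2022).
- [C2] K. Y. Chan, *Quotient branching law for p-adic $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$ I*, arXiv:2212.05919.
- [CDMN] T.-H. Chen, S. Devalapurkar, M. Macerato, D. Nadler, *Relative Langlands duality for linear periods*, arXiv:2610.31771.
- [CG] N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.
- [CMNO] T.-H. Chen, M. Macerato, D. Nadler, J. O'Brien, *Quaternionic Satake equivalence*, arXiv:2207.04078.
- [CY] T.-H. Chen, L. Yi, *Singularities of orbit closures in loop spaces of symmetric varieties*, preprint.
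- [D] C. Dodd, *Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras*, arXiv:1108.4028.
- [DLP] C. De Concini, G. Lusztig, C. Procesi, *Homology of the zero-set of a nilpotent vector field on a flag manifold*, J. Amer. Math. Soc. 1 (1988).
- [EM] S. Evens, I. Mirković, *Fourier transform and the Iwahori–Matsumoto involution*, Duke Math. J. 86 (1997).
- [FHT] D. Freed, M. Hopkins, C. Teleman, *Twisted equivariant K-theory with complex coefficients*, J. Topol. 1 (2008).
- [GGP] W. T. Gan, B. Gross, D. Prasad, *Branching laws for classical groups: the non-tempered case*, Compos. Math. 156 (2020).
- [GL] D. Gaitsgory, S. Lysenko, *Metaplectic Whittaker category and quantum groups: the "small" FLE*, arXiv:1903.02279.
- [GN] D. Gaitsgory, D. Nadler, *Spherical varieties and Langlands duality*, Mosc. Math. J. 10 (2010).
- [HL] Q. P. Ho, P. Li, *Revisiting mixed geometry*, arXiv:2202.04833.
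- [HP] D. Halpern-Leistner, D. Pomerleano, *Equivariant Hodge theory and noncommutative geometry*, Geom. Topol. 24 (2020).
- [Ka] S. Kato, *An algebraic study of extension algebras*, Amer. J. Math. 139 (2017).
- [KL] D. Kazhdan, G. Lusztig, *Proof of the Deligne–Langlands conjecture for Hecke algebras*, Invent. Math. 87 (1987).
- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [L1] G. Lusztig, *Cells in affine Weyl groups*, Adv. Stud. Pure Math. 6 (1985).
- [L2] G. Lusztig, *Study of perverse sheaves arising from graded Lie algebras*, Adv. Math. 112 (1995).
- [LPY] M. Lin, T. Pham, J. Yu, *On a tamely ramified local relative Langlands conjecture via categorical representations*, arXiv:2510.25231.
- [LV] D. Luna, T. Vust, *Plongements d'espaces homogènes*, Comment. Math. Helv. 58 (1983).
- [LY] G. Lusztig, Z. Yun, *$\mathbb Z/m$-graded Lie algebras and perverse sheaves, I*, Represent. Theory 21 (2017).
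- [MR] C. Mautner, S. Riche, *Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirković–Vilonen conjecture*, J. Eur. Math. Soc. 20 (2018).
- [MW] C. Mœglin, J.-L. Waldspurger, *Sur les conjectures de Gross et Prasad. II*, Astérisque 347 (2012).
- [Pas] J. Pas, *Uniform p-adic cell decomposition and local zeta functions*, J. Reine Angew. Math. 399 (1989).
- [Pr] D. Prasad, *Ext-analogues of branching laws*, Proc. ICM 2018.
- [S] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
- [Sa] Y. Sakellaridis, *On the unramified spectrum of spherical varieties over p-adic fields*, Compos. Math. 144 (2008).
- [Sh] G. Shtotland, *Relative Kazhdan–Lusztig isomorphism for $\mathrm{GL}_{2n}/\mathrm{Sp}_{2n}$*, arXiv:2601.22846.
- [So] M. Solleveld, *Graded Hecke algebras, constructible sheaves and the p-adic Kazhdan–Lusztig conjecture*, J. Algebra (2025).
- [TY] R. Travkin, R. Yang, *Iwahori Gaiotto conjecture for cotangent type*, arXiv:2610.08243.
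- [TY0] R. Travkin, R. Yang, *Untwisted Gaiotto equivalence*, Adv. Math. 435 (2023).
- [W] J.-L. Waldspurger, *Une variante d'un résultat de Aizenbud, Gourevitch, Rallis et Schiffmann*, Astérisque 346 (2012).
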